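\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\cc{\mathbb{C}}
\def\pp{\mathbb{P}}
\def\zz{\mathbb{Z}}
\def\lra{\longrightarrow}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Prescribed singularities of $n\theta$-divisors in the Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Consider a smooth complex projective curve $C$ of genus $g$, its Jacobian $JC$, and a symmetric theta divisor $\Theta_0\subset JC$ with numerical class $\theta$. The sections of $\cO(n\Theta_0)$ are the theta functions of order $n$. They form a space of dimension $n^g$, filtered by the subspaces
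$$\Gamma(n,m)=\{f\in H^0(JC,\cO(n\Theta_0))\mid \mult_0 f\geq m\}.$$
A count of Taylor coefficients gives
\begin{equation}\label{expected}
\dim\Gamma(n,k+1)\geq n^g-\binom{g+k}{g}.
\end{equation}
Equality means that $|n\Theta_0|$ \emph{separates $k$-jets} at the origin, i.e.\ that the Taylor expansion of a theta function can be prescribed up to degree $k$.

For $n=2$ this count fails, and not only because the functions are even. Every element of $\Gamma_{00}=\Gamma(2,4)$ vanishes on the surface $C-C$ (see \cite{gg}, \cite{welters}), and the KP equation is a linear relation among the Taylor coefficients of degree at most $4$. Pauly and Previato \cite{pp} studied the next space $\Gamma_{000}=\Gamma(2,6)$, left its dimension open in general, and asked what happens for higher multiplicities. Behind these questions lies a more basic one. Does the curve force relations of low degree on theta functions of every order, or is this special to $n=2$?

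Two general results apply. By Bauer and Szemberg \cite{bs}, $|n\Theta_0|$ separates $(n-2)$-jets. By Demailly's theorem (\cite{pos}, Thm.~5.1.17), it separates $k$-jets if $n\varepsilon>g+k$, where $\varepsilon$ is the Seshadri constant of $(JC,\theta)$. For recent work on jets on abelian varieties see \cite{alv}, \cite{ap}, \cite{caucci}. Lazarsfeld \cite{periods} used the surface $C-C$ to show that $\varepsilon\leq\sqrt g$. So Demailly's theorem says nothing about Jacobians until $n$ exceeds $\sqrt g$. Since separation of $k$-jets implies $n\varepsilon\geq k$, his inequality also shows that, on any Jacobian,
\begin{equation}\label{upper}
|n\Theta_0|\text{ separates $k$-jets at some point}\quad\Longrightarrow\quad k\leq n\sqrt g .
\end{equation}
For fixed $n$ we know of no published lower bound for Jacobians that grows with $g$. Our main result is that \eqref{upper} gives the true order of magnitude from $n=5$ on.

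\begin{thm}\label{main}
Let $g\geq10$, $n\geq5$ and
$$0\leq k<\frac{(2n-9)(\sqrt g+1)}{4}.$$
For a general curve $C$ of genus $g$, the series $|n\Theta_0|$ separates $k$-jets at every point of $JC$. In particular
$$\dim\Gamma(n,k+1)=n^g-\binom{g+k}{g},$$
and every hypersurface of degree $k$ in canonical space is the projectivized tangent cone at the origin of an $n\theta$-divisor.
\end{thm}

The bound in the theorem is at least $n\sqrt g/20$. Thus the first linear relation among the Taylor coefficients occurs in a degree comparable to $n\sqrt g$, uniformly in $n\geq 5$ and $g$.

We prove Theorem \ref{main} for every \emph{K3 curve}, by which we mean a smooth curve whose class generates the Picard group of a K3 surface. The term $g$ in Demailly's theorem is the multiplicity needed to create a log canonical centre at a point. The Seshadri constant provides this multiplicity only in a class at least $\sqrt g\,\theta$. The next theorem, with $t$ close to $2g/9$, provides it in a class close to $\frac92\theta$.

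\begin{thm}\label{lc}
Let $C$ be a K3 curve of genus $g\geq10$. For all but finitely many rational numbers $t$ with $0<t<2g/9$, there are an integer $N>0$ and a linear series of class $N\theta$ on $JC$ whose base ideal $\fb$ has the following properties:
\begin{enumerate}
\item[(1)] $\fb$ vanishes to order at least $Nt$ at the origin;
\item[(2)] the zero set of $\fb$ lies in $C_d-C_d$, where $d=\lfloor t\rfloor$;
\item[(3)] the pair $(JC,\fb^{\,g/(Nt)})$ is log canonical.
\end{enumerate}
\end{thm}

The series comes from a moduli space of complexes on the K3 surface (section 2). The wall-crossing we use is due to Arcara and Bertram \cite{ab}, and the ample class to Bayer and Macr\`\i\ \cite{bm1}. The new point is (3). We show that the tangent cone of the series at a base point is a series of the same kind on an extension space, and then argue by induction (section 3). This is modelled on Bertram's elementary transformations along secant varieties \cite{bertram}. In section 4 we bound $\varepsilon$ from below and conclude by Nadel vanishing.

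The method does not reach $n\leq4$. For these orders we prove a weaker bound, by degeneration (section 5).

\begin{thm}\label{low}
There is an absolute constant $c$ such that, for $k\geq2$ and a general curve of genus $g\geq k^{ck}$,
\begin{enumerate}
\item[(1)] $|2\Theta_0|$ separates $k$-jets at a general point of $JC$;
\item[(2)] $|n\Theta_0|$ separates $k$-jets at every point of $JC$, for all $n\geq3$.
\end{enumerate}
\end{thm}

So, among the orders $n\geq2$, relations whose degree is bounded independently of the genus occur on general Jacobians only for $n=2$, and only at special points.

\bigskip

{\em Notation.}
\begin{itemize}
\item $K$ is the canonical bundle of $C$, and $\fm$ is the ideal of the origin of $JC$.
\item $C_d$ is the $d$-th symmetric product, and $C_d-C_d\subset JC$ is the set of bundles $\cO(D-D')$ with $D,D'\in C_d$.
\item $|Z|$ is the length of a finite scheme $Z$, and $E^\vee$ is the derived dual of a complex $E$.
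\item $\pp V$ is the space of lines in $V$.
\item We write lc for log canonical. When we say that $(X,\fb^\gamma)$ is lc, this includes $\fb\neq0$.
\end{itemize}

\section{Complexes on a K3 surface}

In sections 2 to 4, $S$ is a K3 surface with $\pic(S)=\zz H$ and $H^2=2g-2$, $g\geq10$, and $i:C\hookrightarrow S$ is a smooth curve in $|H|$. Such pairs exist for every $g$.

\subsection{Preliminaries on stability conditions}

For a complex $E$ on $S$ with $\ch(E)=(r,cH,e)$ and a real number $\tau$, put
$$\iota(E)=2c-r,\qquad \rho_\tau(E)=e-c(g-1)+\tau r .$$
Let $\cA$ be the abelian category of complexes $E$, with cohomology in degrees $-1$ and $0$, such that $\cH^{-1}(E)$ is torsion free with Harder--Narasimhan slopes $c/r\leq\frac12$, and $\cH^0(E)$ modulo torsion has Harder--Narasimhan slopes $c/r>\frac12$.

For $\tau<(g-1)/4$ the function $-\rho_\tau+\sqrt{-1}\,\iota$ defines a stability condition with heart $\cA$, lying in Bridgeland's distinguished component \cite{bridgeland}. Up to rescaling the imaginary part, this is the family of \cite{ab}, \S3. If $u$ denotes the parameter used there, then $\tau=(g-1)(\frac14-u^2)$. Thus $\iota\geq0$ on $\cA$, and $\rho_\tau>0$ on nonzero objects with $\iota=0$. We call an object $\tau$-stable if it is stable for the slope $\rho_\tau/\iota$. The Mukai vector of such an object has square at least $-2$. Note that $2g/9<(g-1)/4$.

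We call $E\in\cA$ \emph{pure} if it has no nonzero subobject with $\iota=0$. A pure object with $\iota=1$ is $\tau$-stable for every $\tau$. For finite subschemes $Z,W\subset S$, the objects
$$A_Z=I_Z(H),\qquad B_W=I_W^\vee[1]$$
are pure with $\iota=1$ (\cite{ab}, \S3), and
\begin{equation}\label{slopes}
\rho_\tau(A_Z)=\tau-|Z|,\qquad \rho_\tau(B_W)=|W|-\tau .
\end{equation}
An object is \emph{of class $v$} if its Chern character is $(0,H,g-1)$. It then has $\iota=2$ and $\rho_\tau=0$. For $\xi\in JC$ the sheaf $E_\xi=i_*(K\otimes\xi)$ is a pure object of class $v$.

The following lemma is essentially the classification in \cite{ab}, \S3. We give a proof in the form that we need.

\begin{lem}\label{walls}
Let $\tau\leq2g/9$, and let $E$ be a pure object of class $v$ which is either a sheaf or $\tau_0$-semistable for some $\tau_0<\tau$. If $E$ is not $\tau$-stable, there is an exact sequence in $\cA$
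\begin{equation}\label{destab}
0\lra A_Z\lra E\lra B_W\lra0,\qquad |Z|=|W|=\ell\leq\tau .
\end{equation}
\end{lem}

\begin{proof}
A proper subobject with $\iota=2$ has $\rho_\tau<0$. So $E$ has a subobject $A$ with $\iota(A)=1$ and $\rho_\tau(A)\geq0$. Enlarge $A$ by the maximal subobject of $E/A$ with $\iota=0$. Then $A$ and $B=E/A$ are both pure, hence stable, and still $\rho_\tau(A)\geq0$.

The rank $r$ of $A$ is odd, and we claim that it is positive. If $E$ is a sheaf, then so is $A$. Otherwise $\rho_{\tau_0}(A)\leq0\leq\rho_\tau(A)$, which gives $r\geq0$. The square of the Mukai vector of $A$ is
$$\tfrac12(g-1)(1-r^2)-2r\rho_\tau(A)+2(\tau-1)r^2\ \leq\ \tfrac12(g-1)-r^2\left(\tfrac{g}{18}+\tfrac32\right).$$
For $r\geq3$ this is at most $-14$. Hence $r=1$, and $B$ has rank $-1$.

If a pure object with $\iota=1$ has $\cH^{-1}\neq0$, then $\iota(\cH^{-1}[1])=1$. In that case $\cH^0$ has finite length and the rank is negative. So $A$ is a sheaf. Its torsion subsheaf has even $\iota$, hence $\iota=0$, and vanishes by purity. Thus $A=A_Z$.

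Likewise $\cH^0(B)$ has finite length and $\cH^{-1}(B)=I_Y$ for a finite scheme $Y$. As $\cO_Y$ is a subobject of $I_Y[1]$, the scheme $Y$ is empty. An object of $\cA$ with $\cH^{-1}$ locally free, $\cH^0$ of finite length, and no nonzero subobject of finite support, is the shifted dual of a torsion-free sheaf (\cite{ab}, \S3). So $B=B_W$. Chern characters give $|Z|=|W|$, and \eqref{slopes} gives $|Z|\leq\tau$.
\end{proof}

In particular the sheaves $E_\xi$ are $\tau$-stable for $\tau<0$.

\subsection{The extension spaces $V(Z,W)$}

A \emph{pair of length $\ell$} is a pair $(Z,W)$ with $|Z|=|W|=\ell$. We write $(Z',W')\supset(Z,W)$ if $Z'\supset Z$ and $W'\supset W$. Set
$$V(Z,W)=\Ext^1(A_Z,B_W).$$
By Serre duality,
$$V(Z,W)^*=\Ext^1(B_W,A_Z)=H^0(S,I_Z\otimes^LI_W(H)).$$
If $(Z',W')\supset(Z,W)$, the natural maps $A_{Z'}\to A_Z$ and $B_W\to B_{W'}$ induce a \emph{restriction map} $V(Z,W)\to V(Z',W')$. A vector $u\in V(Z,W)$ defines an extension
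\begin{equation}\label{ext}
0\lra B_W\lra E(u)\lra A_Z\lra0,
\end{equation}
in which the terms of \eqref{destab} appear in the opposite order.

\begin{lem}\label{next}
Let $(Z,W)$ have length $\ell<\tau\leq2g/9$, and let $u\neq0$. If $E(u)$ is not $\tau$-stable, it fits in an exact sequence
$$0\lra A_{Z'}\lra E(u)\lra B_{W'}\lra0,$$
where $(Z',W')\supset(Z,W)$ has length $\ell'$ with $\ell<\ell'\leq\tau$. Up to nonzero scalars, the induced maps $A_{Z'}\to A_Z$ and $B_W\to B_{W'}$ are the natural ones.
\end{lem}

\begin{proof}
By \eqref{slopes} the object $E(u)$ is $\ell$-semistable, so Lemma \ref{walls} gives the sequence, with $\ell'\leq\tau$. Comparing $\tau$-slopes, we get
$$\Hom(A_{Z'},B_W)=\Hom(A_Z,B_{W'})=0.$$
Hence both induced maps are nonzero. A nonzero map between ideal sheaves of finite subschemes of $S$ is a multiple of an inclusion. This applies to the first map and to the dual of the second. Finally, $Z'=Z$ would split \eqref{ext}.
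\end{proof}

In particular $E(u)$ is $\tau$-stable for $\tau$ slightly larger than $\ell$.

Given a sequence \eqref{destab}, composition with its two arrows defines a map $\Ext^1(E,E)\to V(Z,W)$. We next estimate its rank on the tangent space of the Jacobian.

\begin{lem}\label{rank}
Suppose that $E=E_\xi$ fits in a sequence \eqref{destab}. Then $\xi\in C_\ell-C_\ell$. For every pair $(Z',W')\supset(Z,W)$ of length $\ell'$, the composite
\begin{equation}\label{comp}
T_\xi JC\lra\Ext^1(E,E)\lra V(Z,W)\lra V(Z',W')
\end{equation}
has rank at least $g-4\ell'$.
\end{lem}

\begin{proof}
The cohomology sheaves of \eqref{destab} form an exact sequence
$$0\lra\cO_S\stackrel{s}{\lra}I_Z(H)\lra E\lra\mathcal{E}xt^2(\cO_W,\cO_S)\lra0.$$
So $s$ is an equation of $C$, the scheme $Z$ lies on $C$, and $K(-Z)$ is a subsheaf of colength $\ell$ in $K\otimes\xi$. This proves the first assertion.

Near $E$ the moduli space of sheaves is the relative Picard variety over $|H|$. Its fibres are Lagrangian for the form given by Serre duality \cite{beauville}. So the differential of the support map identifies
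$$(T_\xi JC)^*=\Ext^1(E,E)/T_\xi JC$$
with $H^0(H)/\cc s$. The transpose of \eqref{comp} is therefore
\begin{equation}\label{transp}
\Ext^1(B_{W'},A_{Z'})\to\Ext^1(B_W,A_Z)\to\Ext^1(E,E)\to H^0(H)/\cc s .
\end{equation}
The middle arrow is, up to sign, the Kodaira--Spencer map of the family of extensions of $B_W$ by $A_Z$. The extension with class $\varphi$ is the cone of $\varphi:I_W^\vee\to I_Z(H)$. Away from $Z\cup W$, it is the cokernel of the section of $H$ obtained from $\varphi$ by the multiplication $I_Z\otimes^LI_W\to\cO_S$. Hence, up to a nonzero scalar, \eqref{transp} is the multiplication map
$$H^0(I_{Z'}\otimes^LI_{W'}(H))\lra H^0(H)/\cc s .$$
The cone of $I_{Z'}\otimes^LI_{W'}\to I_{Z'}I_{W'}$ has finite support and lies in negative degrees. So the image of the multiplication map is that of $H^0(I_{Z'}I_{W'}(H))$. Since $h^0(H)=g+1$, it remains to show that $I_{Z'}I_{W'}$ has colength at most $4\ell'$.

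This is a local question. Let $I,I'$ be ideals of colengths $a,b$ in a local ring of $S$. We may assume $a>0$. By Lech's inequality \cite{lech}, the Hilbert--Samuel multiplicity of $I$ is at most $2a$. So two general elements of $I$ generate an ideal $\mathfrak q$ of colength at most $2a$. The module $\mathfrak q/\mathfrak qI'$ has two generators and is killed by $I'$, so its length is at most $2b$. Thus $II'\supset\mathfrak qI'$ has colength at most $2a+2b$.
\end{proof}

\subsection{The determinant bundle}

The walls for the class $v$ are locally finite. None of them contains a segment of our family, because a class on which $\rho_\tau$ vanishes identically in $\tau$ is proportional to $v$. So only finitely many $t\in[0,2g/9]$ lie on a wall. We fix a rational number $t$ with $0<t<2g/9$ which is not an integer and lies on no wall.

Let $N$ be an even positive integer with $Nt\in\zz$, let $p\in S\setminus C$, and put
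$$w=-\tfrac N2\big([\cO_S]+[\cO_S(-H)]\big)-N\left(t-\tfrac{g+3}{2}\right)[\cO_p]\in K_0(S).$$
By Riemann--Roch, $\chi(E\otimes w)=-N\rho_t(E)$. In particular
\begin{equation}\label{weight}
\chi(B_W\otimes w)=N(t-|W|).
\end{equation}
A perfect complex $\cE$ on $S\times T$ gives a line bundle
$$\lambda(\cE)=\det R\mathrm{pr}_{T*}(\cE\otimes w)$$
on $T$. For the family of sheaves $E_\xi$ over $JC$ it has class $N\theta$, since the determinant of cohomology of a normalized Poincar\'e bundle has class $-\theta$.

Let $M_\tau$ be the moduli space of $\tau$-stable objects of class $v$. It is open in the algebraic space of simple complexes, and smooth of dimension $2g$ (\cite{toda}, \cite{inaba}). We work with the smooth, non-separated space
$$M=\bigcup_{\tau\leq t}M_\tau .$$
It contains the sheaves $E_\xi$, and the nonsplit extensions $E(u)$ for all pairs of length $\ell<t$. Since $\chi(E\otimes w)=0$ for $E$ of class $v$, scalar automorphisms act trivially on $\lambda$. So there is a line bundle $\cL$ on $M$ whose pull-back under the classifying map of any family $\cE$ is $\lambda(\cE)$.

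By \cite{bm1}, Thm.~1.3, the space $M_t$ is a projective variety, and the divisor class attached there to the stability condition is ample. The degree of that class on a family $\cE$ over a complete curve is a fixed positive multiple of $-\rho_t(R\mathrm{pr}_{S*}\cE)=\deg\lambda(\cE)/N$. So $\cL$ is ample on $M_t$. We replace $N$ by a multiple so that
$$\Sigma=H^0(M_t,\cL)$$
has no base points on $M_t$.

\begin{lem}\label{extend}
Every $\sigma\in\Sigma$ extends uniquely to a section of $\cL$ over $M$.
\end{lem}

\begin{proof}
By Lemma \ref{walls}, a point of $M\setminus M_t$ is a nonsplit extension \eqref{destab} with $\ell<t$. Comparing slopes for $\tau>\ell$ and for $\tau<\ell$, we see that there are no nonzero maps between $A_Z$ and $B_W$ in either direction. Riemann--Roch and Serre duality then give $\dim\Ext^1(B_W,A_Z)=g+1-2\ell$. So these extensions depend on at most $4\ell+(g-2\ell)$ parameters. Their codimension in the smooth space $M$ is at least $g-2\ell\geq2$.
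\end{proof}

Every family in $M$ over a variety $T$ thus carries the pull-back of $\Sigma$. For $T=JC$ this is the linear series of Theorem \ref{lc}.

For a pair $(Z,W)$ of length $\ell<t$, the universal extension over $\pp V(Z,W)$ has sub $B_W\boxtimes\cO(1)$ and quotient $A_Z\boxtimes\cO$. By \eqref{weight} its determinant bundle is $\cO(N(t-\ell))$. So each $\sigma\in\Sigma$ gives a homogeneous polynomial $\sigma_{Z,W}$ of degree $N(t-\ell)$ on $V(Z,W)$.

\section{Proof of theorem \ref{lc}}

\subsection{Tangent cones}

\begin{lem}\label{cone}
Let $\cE$ be a family of objects of $M$ over a smooth variety $T$. Suppose that its member $E$ at a point $o$ fits in a sequence \eqref{destab} with $\ell<t$, and that the map
$$\kappa:T_oT\lra\Ext^1(E,E)\lra V(Z,W)$$
has rank at least $2$. Then the pull-back to $T$ of each $\sigma\in\Sigma$ vanishes at $o$ to order at least $e=N(t-\ell)$. Its term of degree $e$ is $\sigma_{Z,W}\circ\kappa$, up to a nonzero constant independent of $\sigma$.
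\end{lem}

\begin{proof}
Let $\tilde T$ be the blow-up of $T$ at $o$, let $D=\pp T_oT$ be the exceptional divisor, and let $\tilde\cE$ be the pulled back family. We define its elementary transform $\cE'$ by the triangle
$$\cE'\lra\tilde\cE\lra B_W\boxtimes\cO_D .$$
Away from $D$ the two families agree. By \eqref{weight}, this identification extends to an isomorphism
$$\lambda(\cE')\cong\lambda(\tilde\cE)(-eD).$$
As usual for elementary transformations (\cite{bertram}; for complexes, \cite{ab}, \S5), the member of $\cE'$ at $[x]\in D$ is the extension $E(\kappa(x))$. So over $\tilde T\setminus\pp(\ker\kappa)$ the complex $\cE'$ is a family in $M$.

On this open set $\sigma$ defines a regular section of $\lambda(\cE')$, which agrees away from $D$ with the pull-back of $\sigma$ from $T$. This gives the order of vanishing. It also shows that the term of degree $e$, viewed as a section over $D\setminus\pp(\ker\kappa)$, is the pull-back of $\sigma_{Z,W}$ under the linear projection to $\pp V(Z,W)$. The isomorphism of line bundles involved does not depend on $\sigma$. It is given by a constant, because $\pp(\ker\kappa)$ is empty or has codimension at least $2$ in $D$.
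\end{proof}

\subsection{The induction}

We use three standard facts about ideals on smooth varieties.
\begin{enumerate}
\item[(a)] Log canonicity is preserved by smooth pull-back.
\item[(b)] Let $\fb$ be generated by functions $f_j$ vanishing to order at least $e$ at $o$, and let $\fb_0$ be generated by their terms of degree $e$. If $\fb_0^\gamma$ is lc at $0$, then $\fb^\gamma$ is lc at $o$. This is the semicontinuity of the log canonical threshold (\cite{pos}, \S9.5.D), applied to the family $a^{-e}f_j(az)$, $a\in\cc$.
\item[(c)] Let $\fb$ be generated by forms of degree $e$ on a vector space $U$. If $\fb^\gamma$ is lc on $U\setminus\{0\}$ and $\gamma e\leq\dim U$, then it is lc on $U$. Indeed, on the blow-up of $0$ the pair is locally a product of the induced pair on $\pp U$ and a line with a point of coefficient $\gamma e-\dim U+1\leq1$.
\end{enumerate}

Put $\gamma=g/(Nt)$. Since $t<2g/9$ and $g\geq10$, every integer $\ell$ with $0\leq\ell<t$ satisfies
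\begin{equation}\label{numbers}
\gamma N(t-\ell)=g-\frac gt\,\ell\ \leq\ g-4\ell\qquad\text{and}\qquad g-4\ell\geq2 .
\end{equation}
Let $(Z,W)$ be a pair of length $\ell<t$. We call a subspace $U\subset V(Z,W)$ \emph{large} if, for every pair $(Z',W')\supset(Z,W)$ of length $\ell'<t$, the image of $U$ in $V(Z',W')$ has dimension at least $g-4\ell'$. The case $(Z',W')=(Z,W)$ is included. The image of a large subspace under such a restriction map is again large.

\begin{prop}\label{induction}
Let $U\subset V(Z,W)$ be large, and let $\fb_U$ be the ideal on $U$ generated by the forms $\sigma_{Z,W}$, $\sigma\in\Sigma$. Then $(U,\fb_U^\gamma)$ is lc.
\end{prop}

\begin{proof}
We use descending induction on $\ell$. By (c) and \eqref{numbers}, it is enough to consider a point $u\in U\setminus\{0\}$. If $E(u)$ is $t$-stable, then some $\sigma$ does not vanish at $u$, and there is nothing to prove. By Lemma \ref{next} this is always so when $\ell=\lfloor t\rfloor$.

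Otherwise Lemma \ref{next} gives a sequence
$$0\lra A_{Z'}\lra E(u)\lra B_{W'}\lra0$$
with $\ell<\ell'<t$. Consider the family of extensions \eqref{ext} over $U\setminus\{0\}$. Up to sign, its Kodaira--Spencer map at $u$ sends $x\in U$ to the composite
$$E(u)\lra A_Z\stackrel{x}{\lra}B_W[1]\lra E(u)[1].$$
By the last statement of Lemma \ref{next}, the map $\kappa:U\to V(Z',W')$ is therefore a nonzero multiple of the restriction map. Its image $U'$ is large, and $\dim U'\geq2$ by \eqref{numbers}.

By Lemma \ref{cone}, the generators of $\fb_U$ vanish at $u$ to order at least $N(t-\ell')$, and their terms of that degree generate the pull-back of $\fb_{U'}$ under the linear surjection $U\to U'$. The pair $(U',\fb_{U'}^\gamma)$ is lc by induction. We conclude by (a) and (b).
\end{proof}

We can now finish the proof of Theorem \ref{lc}. Let $\fb$ be the base ideal of the pull-back of $\Sigma$ to $JC$, and let $\xi$ be a zero of $\fb$. Then $E_\xi$ is not $t$-stable, so it fits in a sequence \eqref{destab} with $\ell<t$. By Lemma \ref{rank} we have $\xi\in C_\ell-C_\ell$, which proves (2).

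The same lemma says that the image $U$ of $T_\xi JC$ in $V(Z,W)$ is large. By Lemma \ref{cone}, Proposition \ref{induction}, (a) and (b), the pair $(JC,\fb^\gamma)$ is lc at $\xi$. This proves (3).

At the origin we have the sequence $0\to\cO_S(H)\to i_*K\to\cO_S[1]\to0$, with $\ell=0$. The map $\kappa$ has rank $g$ by Lemma \ref{rank}, so Lemma \ref{cone} gives (1). \qed

\section{Proof of theorem \ref{main}}

\subsection{Curves through the origin}

Put
$$s=\frac{\sqrt g-1}{2},\qquad\varepsilon_0=s+1=\frac{\sqrt g+1}{2}.$$
For $g\geq10$ we have $\varepsilon_0<2g/9$. On a power of $C$, we write $h_a$ for the pull-back of the numerical class $K/2$ from the $a$-th factor, and $\Delta_{ab}$ for the diagonal where the $a$-th and $b$-th entries agree.

\begin{lem}\label{square}
The class $h_1+h_2-s\Delta_{12}$ is nef on $C\times C$.
\end{lem}

\begin{proof}
The Picard group of the Hilbert scheme $S^{[2]}$ has basis $H,\delta$, where $2\delta$ is the class of the locus of non-reduced schemes. Under $C\times C\to C_2\subset S^{[2]}$ these classes pull back to $2h_1+2h_2$ and $\Delta_{12}$. So it suffices to show that $H-2s\delta$ is nef.

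Using the Beauville--Bogomolov form, write a curve class as $R=aH-\frac b2\delta$. Then
$$R\cdot H=(2g-2)a,\qquad R\cdot\delta=b,\qquad R^2=(2g-2)a^2-\tfrac12b^2,$$
and $a,b\in\zz$ if $R$ is integral. By \cite{bm2}, Thm.~12.2 and Prop.~12.6, the Mori cone is generated by classes with $R^2\geq0$ and by integral classes with $R^2\geq-\frac52$.

Since $H-\eta\delta$ is ample for small $\eta>0$, every generator has $a\geq0$, and $b\leq0$ if $a=0$. If $a>0$, the bounds on $R^2$ give $b\leq a\sqrt{4g+1}\leq2a(\sqrt g+1)$. In all cases
$$(H-2s\delta)\cdot R=(2g-2)a-(\sqrt g-1)b\geq0 .\qedhere$$
\end{proof}

\begin{prop}\label{seshadri}
Every integral curve $X\subset JC$ satisfies $\theta\cdot X\geq\varepsilon_0\mult_0X$.
\end{prop}

\begin{proof}
Let $d_0=\lfloor\varepsilon_0\rfloor$. Suppose first that $X\not\subset C_{d_0}-C_{d_0}$. Apply Theorem \ref{lc} with $t$ slightly larger than $\varepsilon_0$. It gives a divisor of class $N\theta$, with multiplicity at least $Nt$ at the origin, which does not contain $X$. The inequality follows.

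Otherwise let $d$ be minimal with $X\subset C_d-C_d$, so that $1\leq d\leq s+1$. Consider the difference map
$$\phi:C^{2d}\lra JC,\qquad(x_1,\dots,x_d,y_1,\dots,y_d)\longmapsto\cO\Big(\sum x_a-\sum y_b\Big).$$
Choose a smooth connected projective curve $Y$ and a map $Y\to C^{2d}$ whose composite $f$ with $\phi$ has image $X$. By minimality of $d$, no $x_a$ coincides identically on $Y$ with a $y_b$.

Let $h$ be the sum of the $2d$ classes $h_a$. Let $\Delta'$ be the sum of the diagonals $x_a=x_b$ and $y_a=y_b$, and let $\Delta''$ be the sum of the diagonals $x_a=y_b$. For $d=1$ the class $\phi^*\theta$ is $h_1+h_2+\Delta_{12}$. The theorem of the cube then gives, for any $d$,
$$\phi^*\theta=h-\Delta'+\Delta''.$$
We use the same letters for the degrees of these classes on $Y$. Summing Lemma \ref{square} over the pairs of factors which occur in $\Delta'$, and then over those which occur in $\Delta''$, we get
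$$(d-1)h\geq s\Delta',\qquad dh\geq s\Delta''.$$
Since $d-1\leq s$, it follows that
\begin{equation}\label{degree}
\deg f^*\theta\ \geq\ \Big(1-\frac{d-1}{s}\Big)h+\Delta''\ \geq\ \frac{s+1}{d}\,\Delta''.
\end{equation}

The curve $C$ has gonality $\lfloor(g+3)/2\rfloor>d$ by \cite{bnp}, so the Abel map embeds $C_d$. Therefore the relative divisors $\sum x_a$ and $\sum y_b$ coincide over the finite subscheme $f^{-1}(0)\subset Y$. Each of the $d$ sections $x_a$ then meets the divisor $\sum y_b$ in a finite scheme of length at least $\deg f^{-1}(0)$. Hence
$$\Delta''\geq d\cdot\deg f^{-1}(0)=d\cdot\deg(Y/X)\cdot\mult_0X .$$
Together with \eqref{degree} this proves the proposition.
\end{proof}

\subsection{Separation of jets}

The hypothesis of Theorem \ref{main} reads $\frac92+k/\varepsilon_0<n$. So we can choose $t$ as in Theorem \ref{lc}, close to $2g/9$, and a small rational number $\eta>0$, such that
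\begin{equation}\label{budget}
\frac gt+\frac{k+\eta g}{\varepsilon_0}<n .
\end{equation}
Let $\mu:\tilde J\to JC$ be a log resolution of $\fb$ and $\fm$. Write $\fb\cO_{\tilde J}=\cO(-F)$ and $\fm\cO_{\tilde J}=\cO(-G)$. The class $N\mu^*\theta-F$ is nef because $\fb$ is a base ideal. The class $\mu^*\theta-\varepsilon_0G$ is nef by Proposition \ref{seshadri}. Put
$$D=(1-\eta)\frac{g}{Nt}\,F+(k+\eta g)\,G,\qquad\cJ=\mu_*\cO_{\tilde J}(K_{\tilde J}-\lfloor D\rfloor).$$

Let $L$ be any line bundle of class $n\theta$. By \eqref{budget}, $\mu^*L-D$ is nef and big. Kawamata--Viehweg vanishing and local vanishing (\cite{pos}, \S9.4) give
$$H^1(JC,L\otimes\cJ)=0 .$$
By Theorem \ref{lc} (3), the multiplier ideal $\cJ$ is trivial away from the origin. Consider the divisor on $\tilde J$ which comes from the ordinary blow-up of the origin. Its coefficient in $K_{\tilde J}$ is $g-1$. Its coefficient in $D$ is at least $g+k$, by Theorem \ref{lc} (1). So $\cJ\subset\fm^{k+1}$, and both arrows in
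$$H^0(L)\lra H^0(L\otimes\cO/\cJ)\lra H^0(L\otimes\cO/\fm^{k+1})$$
are surjective. Letting $L$ run through the translates of $\cO(n\Theta_0)$, we obtain Theorem \ref{main} for the K3 curve $C$.

In a family of curves, the pairs $(C,L)$ for which $L$ does not separate $k$-jets at the origin form a closed subset of a scheme which is proper over the base. So the conclusion of the theorem is an open condition on $C$, and it holds for the general curve. \qed

\section{Theta functions of low order}

Part (2) of Theorem \ref{low} follows from part (1). Indeed, by (1), a general line bundle of class $2\theta$ separates $k$-jets at the origin. Any line bundle of class $n\theta$, $n\geq3$, is the product of such a bundle and of $n-2$ general translates of $\cO(\Theta_0)$, and the sections of these translates do not vanish at the origin.

The property in (1) is open in families of principally polarized abelian varieties, so one example in each genus is enough. We find examples near totally degenerate curves. There, as in Mumford's degeneration theory \cite{mumford}, theta functions reduce to exponentials indexed by the lattice points of a Voronoi cell.

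\subsection{Flows on graphs}

We call a finite oriented graph $\mathcal G$ of positive genus \emph{$k$-good} if
\begin{enumerate}
\item[(i)] at each vertex as many edges enter as leave;
\item[(ii)] every cycle of the underlying unoriented graph has length greater than $2k$;
\item[(iii)] $\mathcal G$ remains strongly connected after removing any set of edges of which at most $k$ enter and at most $k$ leave each vertex.
\end{enumerate}
Here the genus is the rank of $\Lambda=H_1(\mathcal G,\zz)$. We regard $\Lambda$ as the lattice of integral flows $\lambda=(\lambda_e)$ on the edges, with the standard scalar product. By (i) it contains $\mathbf 1=(1,\dots,1)$. Let $\mathcal X$ be the set of $\lambda\in\Lambda$ such that
$$\lambda_e\geq0\ \text{ for all }e,\qquad\sum_e\max(\lambda_e-1,0)\leq k .$$

\begin{lem}\label{flows}
Let $\mathcal G$ be $k$-good.
\begin{enumerate}
\item[(1)] Each $\lambda\in\mathcal X$ is the unique point of $\lambda+2\Lambda$ nearest to $\frac12\mathbf 1$.
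\item[(2)] No nonzero polynomial of degree at most $k$ on $\Lambda\otimes\cc$ vanishes on $\mathcal X$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $y=\lambda-\frac12\mathbf 1$. We have to show that $|\nu|^2+\langle y,\nu\rangle>0$ for $0\neq\nu\in\Lambda$. Write $\nu$ as a sum, without cancellation on any edge, of simple cycles $\nu_a$ of lengths $l_a$. Then $|\nu|^2\geq\sum l_a$. Since $|y_e|=\frac12+\max(\lambda_e-1,0)$, condition (ii) gives
$$|\langle y,\nu_a\rangle|\leq\tfrac12l_a+k<l_a .$$

(2) Let $P\neq0$ have degree $j\leq k$, and let $\tilde P$ be the symmetric $j$-linear form attached to its leading term. We choose simple directed cycles $c_1,\dots,c_j$ one after the other, subject to two conditions: $c_a$ has at most one edge in $c_1\cup\dots\cup c_{a-1}$, and $\tilde P(c_1,\dots,c_a,\cdot,\dots,\cdot)\neq0$.

This is possible because the cycles satisfying the first condition span $\Lambda\otimes\cc$. To see this, remove the edges of $c_1,\dots,c_{a-1}$. By (iii) the remaining graph is strongly connected. So its simple directed cycles span its first homology, and each removed edge can be completed to a simple directed cycle by a path in the remaining graph.

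All partial sums of $c_1,\dots,c_j$ lie in $\mathcal X$, and
$$\sum_{I\subset\{1,\dots,j\}}(-1)^{j-|I|}P\Big(\sum_{a\in I}c_a\Big)=j!\,\tilde P(c_1,\dots,c_j)\neq0 .\qedhere$$
\end{proof}

\begin{lem}\label{graphs}
For $k\geq2$ there are $k$-good graphs of genera $g_1$ and $g_1+1$, with $g_1\leq k^{O(k)}$.
\end{lem}

\begin{proof}
Choose primes $p,q\equiv1\bmod4$ with $(\sqrt p-1)^2>4k$ and $q>p^{2k+1}$, such that $p=O(k)$ and $q=O(p^{2k+1})$. By \cite{lps} there is a connected $(p+1)$-regular graph with at most $q^3$ vertices, girth at least $2\log_pq>4k+2$, and second largest eigenvalue at most $2\sqrt p$. Its genus $g_1$ is at most $k^{O(k)}$. We orient it along an Euler tour, so that (i) and (ii) hold.

Divide the vertices into two nonempty sets, the smaller one of size $m$. By the eigenvalue bound, at least $\frac12(\sqrt p-1)^2m>2km$ edges join the two sets. Half of them go in each direction. A removal as in (iii) deletes at most $km$ edges in each direction. So (iii) holds.

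Two opposite vertices of a shortest cycle are at distance greater than $2k$. Identifying them gives a $k$-good graph of genus $g_1+1$.
\end{proof}

\subsection{Proof of theorem \ref{low}}

Let $\mathcal G$ be $k$-good. By (iii) all its vertices have valence at least $4$, so it is the dual graph of a stable curve with rational components. Smooth all the nodes with the same parameter $e^{-2\pi T}$. The period matrices of the resulting curves have the form
$$\Omega_T=\sqrt{-1}\,TQ+O(1)\qquad(T\to\infty),$$
where $Q$ is the Gram matrix of a basis of $\Lambda$ (\cite{fay}, Ch.~III). A basis of the second order theta functions is indexed by the classes $\alpha\in\Lambda/2\Lambda$:
$$\vartheta_\alpha(z)=\sum_{\lambda\in\alpha}\exp2\pi\sqrt{-1}\left(\tfrac14\,{}^t\lambda\,\Omega_T\lambda+{}^t\lambda z\right).$$
Put $z=-\frac14\Omega_T\mathbf 1+u$. Up to a factor independent of $\lambda$ and $u$, the term with index $\lambda$ becomes
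$$\exp2\pi\sqrt{-1}\left(\tfrac14\,{}^ty\,\Omega_T\,y+{}^t\lambda u\right),\qquad y=\lambda-\tfrac12\mathbf 1 .$$

Let $\lambda\in\mathcal X$ and $\alpha=\lambda+2\Lambda$. By Lemma \ref{flows} (1), the difference $|y+2\nu|^2-|y|^2$ is bounded below by a positive multiple of $|\nu|^2$ for $\nu\in\Lambda$. So a suitable multiple of $\vartheta_\alpha$ converges, locally uniformly in $u$, to $\exp(2\pi\sqrt{-1}\,{}^t\lambda u)$. By Lemma \ref{flows} (2), the $k$-jets of these exponentials at $u=0$ span the space of all $k$-jets. Hence, for large $T$, the series $|2\Theta_0|$ separates $k$-jets at one point, and therefore at a general point.

This proves (1) in the genera $g_1$ and $g_1+1$ of Lemma \ref{graphs}. By the K\"unneth formula the property passes to products of principally polarized abelian varieties, and a product of Jacobians is a limit of Jacobians. So (1) holds in every genus $ag_1+b(g_1+1)>0$ with $a,b\geq0$, in particular for all $g\geq g_1^2$. \qed

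\section{Concluding remarks}

\noindent
{\bf 1.} The results can be read as the absence of differential equations. Let $\vartheta$ be Riemann's theta function of a general curve, let $a\in\cc^g$, and let $(n,k)$ be as in Theorem \ref{main} or Theorem \ref{low} (2). Then no nonzero polynomial $P$ of degree at most $k$ satisfies
$$P(\partial_z)\big[\vartheta(z+a_1)\cdots\vartheta(z+a_n)\big]_{z=0}=0\qquad\text{whenever }a_1+\dots+a_n=a .$$
Indeed these products span all sections of a line bundle of class $n\theta$, by irreducibility under the theta group. For $n=2$ and $a=0$, such identities are the bilinear equations of Hirota, and the KP equation is one of them.

\bigskip
\noindent
{\bf 2.} A very general curve satisfies Theorem \ref{main} for all $n$ at once. Letting $n$ tend to infinity, we find that its Jacobian has $\frac12(\sqrt g+1)\leq\varepsilon\leq\sqrt g$. For comparison, the method of minimal periods (\cite{periods}, \cite{buser}) gives a lower bound of order $\log g$.

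\bigskip
\noindent
{\bf 3.} We do not know the best constants in Theorem \ref{main}, nor whether $|3\Theta_0|$ and $|4\Theta_0|$ already separate jets of order comparable to $\sqrt g$. The stability conditions of section 2 end near $t=g/4$, so the log canonical pairs that they can produce have class at least about $4\theta$. Our results also do not compute the spaces $\Gamma(2,m)$ of \cite{pp}, since for $n=2$ the origin is one of the special points excluded in Theorem \ref{low} (1).

\end{document}
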